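\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{question}{Question}
\DeclareMathOperator{\Bd}{Bd}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Cl}{Cl}
\newcommand{\id}{\mathrm{id}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\head}[1]{\par\medskip\noindent{\bfseries\slshape #1.}\ }

\title{\large\bf A UNIVERSAL SURFACE IN $S^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that there is a smooth surface $F\subset S^4$ such that every closed oriented smooth 4-manifold is a cover of $S^4$ branched over $F$. The surface has four components, and no surface with fewer components has this property. We also show that the least number of components of a universal ribbon surface in $B^4$ is two.
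\end{abstract}

\section*{Introduction}

Thurston \cite{T82} discovered a link in $S^3$ which is {\sl universal}, meaning that all closed orientable 3-manifolds are covers of $S^3$ branched over it. Hilden, Lozano and Montesinos \cite{HLM85} then showed that one component is enough.

In dimension four, the work of Piergallini \cite{P95} and of Iori and Piergallini \cite{IP02} represents every closed orientable manifold as a cover of $S^4$ branched over a non-singular surface. This surface depends on the manifold, as it does in the later extensions of their theorem (cf.\ \cite{PZ19} and \cite{BPZ26}). The problem of finding one surface which serves for all manifolds was raised by Piergallini and Zuddas in \cite{PZ05}, where they noted that such a surface cannot be connected. To our knowledge the problem has remained open.

The main theorem of \cite{PZ05} settles the analogous problem for {\sl 2-handlebodies}, that is for the orientable manifolds $B^4\cup\text{1-handles}\cup\text{2-handles}$. These are all covers of $B^4$ branched over one ribbon surface. The surface has five components. The authors reduce this number to three, and ask whether it can be reduced to one.

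We solve the closed problem, and we find the least number of components in both settings.

\begin{thmA}
There is a smooth closed surface $F\subset S^4$ with four components, such that every closed connected oriented smooth 4-manifold $M$ admits an orientation preserving covering $M\to S^4$ branched over $F$, with branching indices in $\{1,2,4\}$. No surface with fewer components is universal, even if orientations are disregarded and all branching indices are allowed. If only the indices $1$ and $2$ are allowed, then the least number of components of a universal surface is five.
\end{thmA}

\begin{thmB}
There is a ribbon surface $F\subset B^4$ consisting of two disks, such that every 2-handlebody is a cover of $B^4$ branched over $F$. No connected surface in $B^4$ has this property.
\end{thmB}

We work in the smooth category. A map $p:M\to S^4$ is a {\sl covering branched over} a surface $F$ if it is an ordinary finite covering over $S^4-F$ and has the local form $(z,w)\mapsto(z^m,w)$ along $p^{-1}(F)$. The integer $m\ge1$ is the {\sl branching index}, and the points where $m>1$ form the {\sl singular surface}. The same terms are used over $B^4$. We allow $p$ to be unbranched over some components of $F$. This only strengthens the lower bounds, and the coverings that we finally produce are branched over every component. A branched covering is determined by its monodromy \cite{F57}, so we may assume that it has the standard local form in any convenient coordinates.

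The normal Euler number of a closed, possibly non-orientable, surface $\Sigma$ in an oriented 4-manifold is denoted by $e(\Sigma)$. A {\sl trivial link} in $S^4$ is a union of 2-spheres bounding disjoint 3-balls. A {\sl ribbon surface} in $B^4$ is obtained from a trivial family of disks by attaching disjoint bands in $S^3$ and pushing their interiors inside.

Section \ref{moves} introduces three moves which can be applied to infinitely many coverings at once. In Section \ref{nodal} we use immersion theory, in place of the symmetrization of \cite{PZ05}, to obtain a universal surface with nodes. In Section \ref{surface} the moves turn it into the surfaces of Theorem A. Section \ref{ribbon} deals with ribbon surfaces, and Section \ref{bounds} contains the lower bounds.

\section{Moves for families of coverings}\label{moves}

Let $X$ be a compact oriented 4-manifold. We call $f:X\to S^4$ a {\sl branched immersion} if it is an orientation preserving immersion outside a closed singular surface in $\Int X$, along which it has the local form $(z,w)\mapsto(z^2,w)$.

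A {\sl nodal surface} $G\subset S^4$ is a finite union of closed connected embedded surfaces, its {\sl members}, which are pairwise transversal and have no triple points. The double points are its {\sl nodes}. A {\sl covering over} $G$ is a branched immersion $p:X\to S^4$, with $X$ closed, which maps its singular surface into $G$. Each singular component then covers a member of $G$. For $x\notin G$, the points of $p^{-1}(x)$ are the {\sl sheets} over $x$.

We shall deal with infinite families of coverings over the same $G$. The changes that we make to a covering may depend on that covering, but the changes made to $G$ must not.

\head{Move 1: grafting}
Let $f:X\to S^4$ and $f_0:S^4\to S^4$ be branched immersions. Suppose that a 3-ball $\Delta\subset S^4$ has lifts $\widetilde\Delta\subset\Int X$ and $\widetilde\Delta_0\subset S^4$, near which $f$ and $f_0$ are embeddings. Cut along both lifts, and glue each side of one cut to the opposite side of the other. The result is a branched immersion of $X\#S^4\cong X$. Besides the singular surfaces of $f$ and $f_0$, it has one singular sphere, lying over $\Bd\Delta$. When $f_0$ is the identity, this is the usual {\sl stabilization}.

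Given a family of coverings over $G$, fix $\Delta$ disjoint from $G$. To each covering of the family we may graft arbitrary coverings $S^4\to S^4$ over $G$, along an arbitrary set of lifts of $\Delta$. All the results are coverings over $G\cup\Bd\Delta$.

\head{Move 2: tubing}
A {\sl site} of $G$ is the unit ball $B$ of a chart $(z,w)$ in which $G$ is given by $z=0$ or by $zw=0$, with base point $x=(1,1)/\sqrt2$. If $p$ is a covering over $G$, each component of $p^{-1}(B)$ is a ball. Either it has degree one, or it is the double cover of $B$ branched over one coordinate disk. In the second case we call it a {\sl block}.

A {\sl pair of sites} consists of two disjoint sites and an orientation reversing diffeomorphism $h:(B,B\cap G,x)\to(B',B'\cap G,x')$. For two sites of the same kind, such an $h$ exists with any prescribed correspondence of the coordinate disks, thanks to the symmetry $(z,w)\mapsto(\bar z,w)$.

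We say that the pair is {\sl matched} for a family $\mathcal P$ of coverings over $G$ if there are finitely many paths $\alpha_1,\dots,\alpha_t$ from $x$ to $x'$ in $S^4-G$ with the following property. For every $p\in\mathcal P$ there is a bijection $\beta\mapsto\beta'$ from the blocks over $B$ to the blocks over $B'$, such that $h$ lifts to a map $\beta\to\beta'$ and some $\alpha_l$ lifts to a path from $\beta$ to $\beta'$.

\begin{lemma}\label{tubing}
Let $\mathcal P$ be a family of coverings over a nodal surface $G=G_0\sqcup U$, where $U$ is a trivial link. Consider finitely many disjoint pairs of sites on $G_0$, which are matched for $\mathcal P$ and contain all the nodes. Let $F_0$ be the abstract closed surface obtained from $G_0$ by deleting the interiors of the sites and gluing by the maps $h$. Then there are an embedding $F_0\subset S^4$ and a trivial link $U'\subset S^4-F_0$, such that the total space of every $p\in\mathcal P$ admits a covering over $F_0\cup U'$.
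\end{lemma}

The cancelling handles used in the proof come from \cite{IP02} and from Move 1 of \cite{PZ05}. What has to be added is a single attaching path that works for the whole family.

\begin{proof}
We describe the construction for one pair; it is carried out for all pairs simultaneously. Given $p:X\to S^4$ in $\mathcal P$, name the sheets $i,j$ of each block $\beta$ and the sheets $i',j'$ of $\beta'$ in such a way that some $\alpha_l$ lifts to a path from $i$ to $i'$. Choose one such $l$ for each block. Let $I_l$ be the set of the sheets $i$ for which $l$ was chosen, $I'_l$ the set of the corresponding sheets $i'$, and $J$ the set of all the sheets $j$.

Independently of $p$, take $2t+1$ small 3-balls. All such balls, for all the pairs, are to be disjoint from each other, from $G$, from the sites and from the given paths. Take loops $\mu_0,\dots,\mu_t$ based at $x$ and $\mu'_1,\dots,\mu'_t$ based at $x'$, which are meridians of the boundary spheres. Each of them crosses its own 3-ball once and misses the others. Stabilize $p$ along these balls, so that $\mu_0$, $\mu_l$ and $\mu'_l$ exchange each sheet of $J$, $I_l$ and $I'_l$ respectively with a new sheet, and fix all other sheets. We add the boundary spheres to $U$, which remains trivial. Reading from left to right, put
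\[
\alpha=\mu_0\,(\mu_1\cdots\mu_t)\,\prod_{l=1}^t\big(\mu_l\,\alpha_l\,\mu'_l\,\alpha_l^{-1}\big)\;\alpha_1\,(\mu'_1\cdots\mu'_t).
\]
Let $\theta$ be the bijection from the sheets over $x$ to the sheets over $x'$ given by lifting $\alpha$.

A lifted path can leave a new sheet only by crossing the 3-ball along which that sheet was attached. So the lift starting at $i\in I_l$ enters a new sheet during the first bracket, and stays there until the $l$-th factor of the product. This factor takes it back to $i$, then to $i'$, and then into another new sheet. It stays there until the last bracket returns it to $i'$. Hence $\theta(i)=i'$. The lift starting at $j\in J$ enters a new sheet at once and never leaves it, so $\theta(j)$ belongs to no block. It follows that, for each block, the sheet $k=\theta^{-1}(j')$ belongs to no block over $B$.

We can therefore lift $h$ to a diffeomorphism $\tilde h:p^{-1}(B)\to p^{-1}(B')$ by setting
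\[
\tilde h(i)=i',\qquad \tilde h(j)=j',\qquad \tilde h(k)=\theta(j)
\]
for each block, and $\tilde h=\theta$ on the remaining sheets. Then $\theta^{-1}\tilde h$ is the product of the disjoint transpositions $(j\;k)$.

By a homotopy in the complement of $G_0\cup U$, make the paths $\alpha$ of the various pairs into disjoint arcs meeting the sites only at their ends. Delete $\Int B$ and $\Int B'$ and glue by $h$. Do the same in $X$, using $\tilde h$. Now $\alpha$ closes up to a loop $\lambda$ with monodromy $\prod(j\;k)$. Perform surgery on $\lambda$ and on all the circles over it. The covering extends over the new copies of $B^2\times S^2$ by $(z,v)\mapsto(z^m,v)$, where $m\in\{1,2\}$ is the degree of the circle. We obtain a covering over $F_0\cup U'$, where $U'$ consists of $U$ and of one belt sphere $\{0\}\times S^2$ for each pair.

In the base, both operations take place in a regular neighborhood of $B\cup\alpha\cup B'$. These neighborhoods are disjoint 4-balls missing $U$, and each of them is replaced by a 4-ball in which the belt sphere is unknotted. So the new base is $S^4$ and $U'$ is a trivial link. None of this depends on $p$.

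The new total space is the upper end of a cobordism obtained from $X\times[0,1]$ by attaching a 1-handle for each component of $p^{-1}(B)$ and a 2-handle for each circle over $\lambda$. A 2-handle runs over a 1-handle once for each sheet that they share. The 1-handle of a sheet $k$ is met only by the 2-handle of the cycle $(j\;k)$, and only once, so we cancel these two. After that, the 1-handle of the block $\{i,j\}$ is met only by the 2-handle of the fixed sheet $i$, once, and these cancel too. Every remaining sheet gives one more cancelling pair. Thus the cobordism is a product, and the total space is still $X$.
\end{proof}

\head{Move 3: folding a trivial link}
The last move is a version for closed surfaces of the reduction of components in Section 4 of \cite{PZ05}.

\begin{lemma}\label{folding}
Let $U\subset S^4$ be a trivial link with $k\ge2$ components, and let $F_0\subset S^4-U$ be a closed surface. Let $K_1\cup K_2\cup K_3$ be a trivial link. There are coverings $f,f':S^4\to S^4$ over $K_1\cup K_2$, branched over both spheres, such that:
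\begin{itemize}
\item[(a)] $U$ is the singular surface of $f$, and $f$ embeds $F_0$ in $S^4-(K_1\cup K_2)$;
\item[(b)] $f'(U)=K_3$, and $f'$ embeds $F_0$ in $S^4-(K_1\cup K_2\cup K_3)$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider the covering of degree $k+1$ with monodromies $(1\;2)(3\;4)\cdots$ around $K_1$ and $(2\;3)(4\;5)\cdots$ around $K_2$. It is obtained from the identity by $k$ stabilizations, so its total space is $S^4$. Its $k$ singular spheres bound disjoint lifts of the 3-balls spanned by $K_1$ and $K_2$, hence they form a trivial link. So do any $k$ of the lifts of $K_3$. By an isotopy, identify $U$ with the first link to define $f$, and with the second one to define $f'$.

It remains to move $F_0$ in $S^4-U$. Join the components of $U$ by $k-1$ standard arcs. The exterior of the union of $U$ and these arcs is $\natural_k(S^1\times B^3)$, a regular neighborhood of a graph $\Gamma$. By general position $F_0$ misses the arcs, so we may assume that it lies in this neighborhood. Again by general position, $\Gamma$ misses the preimages of the $K_i$ and is mapped injectively. The covering is then an embedding near $\Gamma$. An isotopy supported in $S^4-U$ brings $F_0$ as close to $\Gamma$ as we like, and we compose the covering with the resulting diffeomorphism.
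\end{proof}

\section{Covering presentations over a fixed nodal surface}\label{nodal}

Fix disjoint surfaces $N_+,N_-\subset S^4$, both diffeomorphic to $T^2\#RP^2$, with $e(N_\pm)=\pm2$. They are obtained by adding a trivial handle to the two standard projective planes. Let $V$ be a closed tubular neighborhood of $N=N_+\cup N_-$, and put $Y=\Bd V$. The aim of this section is the following.

\begin{proposition}\label{presentation}
There is a nodal surface $G_1=N_+\cup N_-\cup S_1\cup\dots\cup S_m$, in which each $S_j$ is an unknotted sphere, such that every closed connected oriented 4-manifold admits a covering over $G_1$ which is branched over both $N_+$ and $N_-$.
\end{proposition}

We need the Smale--Hirsch theory (cf.\ \cite{H59} and \cite{EM02}). A {\sl formal immersion} is a fiberwise injective map of tangent bundles. It is {\sl holonomic} where it is the differential of a map.
\begin{itemize}
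\item[(H1)] In positive codimension, a formal immersion of a compact manifold which is holonomic near the boundary is homotopic to a holonomic one, relative to a neighborhood of the boundary. Immersions of a closed manifold with homotopic differentials are regularly homotopic.
\item[(H2)] In codimension zero, let $P$ be a subpolyhedron of positive codimension in the source. A formal immersion which is holonomic near a subpolyhedron $P'\subset P$ is homotopic, relative to a neighborhood of $P'$, to one which is holonomic near $P$. Consequently, every formal immersion of a compact connected manifold with non-empty boundary is homotopic to a holonomic one, if no boundary condition is imposed.
\end{itemize}

Formal immersions of an oriented 4-manifold $X$ in $S^4$ will always preserve orientation. Every oriented 4-plane of $\R^5$ is the tangent plane of $S^4$ at exactly one point. Hence a formal immersion of $X$ in $S^4$ is the same thing as a fiberwise injective linear map $TX\to\R^5$ or, up to homotopy, an oriented trivialization of $TX\oplus\R$. In particular, {\sl the differential of an immersion $X\to\R^5$ is a formal immersion in $S^4$}. The word holonomic will refer to the target $S^4$.

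\head{Filling with singular spheres}
A branched immersion is {\sl spherical} if each of its singular components is a sphere, which it embeds as an unknotted sphere in $S^4$. The images of different components may meet.

We shall glue branched immersions along boundary components on which they agree and which carry opposite orientations. The union has a smooth structure for which the map is an immersion along the seam. By uniqueness of collars, it has the expected diffeomorphism type.

\begin{lemma}\label{regular}
Let $i_0,i_1:Z\to S^4$ be regularly homotopic immersions of a closed oriented 3-manifold. There is a spherical branched immersion $Z\times[0,1]\to S^4$ which restricts to $i_0$ and $i_1$ at the two ends.
\end{lemma}

A related use of stabilization, for curves in $S^2$, appears in Section 5 of \cite{X26}.

\begin{proof}
For any two immersions of $Z$, write $i_0\prec i_1$ if the conclusion holds. This relation is transitive, by gluing. It is also open in both arguments, since a small perturbation of the boundary values extends over collars. It suffices to prove that $i\prec i$ for every $i$. Indeed, every $i$ then has a neighborhood in which any two immersions are related, and we can subdivide the regular homotopy.

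Extend $i$ to an orientation preserving immersion $\eta:Z\times[-1,1]\to S^4$ with $\eta(x,0)=i(x)$. Taking it thin enough, we find balls $D_1,\dots,D_n\subset Z$, whose interiors cover $Z$, such that $\eta$ is an embedding near each $D_a\times[-1,1]$. For $u:Z\to(-1,1)$ put $i_u(x)=\eta(x,u(x))$. We claim that, if $D$ is one of these balls,
\[
u<v\ \text{ on }Z-\Int D\quad\Longrightarrow\quad i_u\prec i_v .
\]

Let $w=(u+v)/2$, and stabilize $\eta$ along the graph of $w|_D$. We get a spherical branched immersion of a manifold $X\cong Z\times[-1,1]$. Consider the open subsets
\[
O_-=\{(x,t): t<w(x)\text{ or }x\in\Int D\},\qquad O_+=\{(x,t): t>w(x)\text{ or }x\in\Int D\}
\]
of $Z\times[-1,1]$. They embed disjointly in $X$, compatibly with the maps to $S^4$. Namely, the part of $O_-$ below the graph of $w$ stays where it is, while the rest goes through the cut into the new sheet, on the upper side of the cut. The set $O_+$ is treated symmetrically. Since $u<w<v$ outside $\Int D$, we have $\{t\le u(x)\}\subset O_-$ and $\{t\ge v(x)\}\subset O_+$. These two sets become disjoint collars of the two ends of $X$, which miss the singular sphere. Removing them proves the claim.

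Now take a partition of unity $\lambda_1,\dots,\lambda_n$ with $\lambda_a$ supported in $\Int D_a$. Put $u_0=0$ and $u_a=u_{a-1}+(1/n-\lambda_a)/2$. Then $|u_a|\le1/2$, the claim gives $i_{u_{a-1}}\prec i_{u_a}$, and $u_n=0$. So $i\prec i$.
\end{proof}

\begin{lemma}\label{filling}
Let $Q$ be a compact connected oriented 4-manifold with non-empty boundary. If a formal immersion of $Q$ in $S^4$ equals $df$ near $\Bd Q$, then there is a spherical branched immersion $Q\to S^4$ which equals $f$ near $\Bd Q$.
\end{lemma}

\begin{proof}
Let $Q'$ be the complement of a thin open collar of $\Bd Q$. By (H2), the formal immersion is homotopic on $Q'$ to the differential of an immersion $f'$. By (H1), the restrictions of $f'$ and $f$ to $\Bd Q'$ are regularly homotopic. Use $f'$ on $Q'$ and $f$ on the collar, and insert between them the cylinder given by Lemma \ref{regular}.
\end{proof}

\head{The singular surface over $N$}
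We now remove the obstructions to the existence of a formal immersion.

\begin{lemma}\label{characteristic}
Let $M$ be closed, connected and oriented. There are a closed surface $R\subset M$, with tubular neighborhood $W$, and an orientation preserving covering $q:W\to V$ branched over $N$, with index $2$ along $R=q^{-1}(N)$, such that $dq$ extends from $\Bd W$ to a formal immersion of $E=\Cl(M-W)$ in $S^4$.
\end{lemma}

\begin{proof}
Let $\sigma$ be the signature of $M$. The class $w_2(M)$ has an integral lift, which is dual to a connected oriented surface $R_0$, and $e_0=e(R_0)\equiv\sigma \pmod 8$ (cf.\ \cite{GS99}). Let $g_0$ be the genus of $R_0$. Choose a large multiple $k_-$ of $4$, and put $k_+=k_--\sigma$. The numbers
\[
a_+=\frac{3k_+-e_0}4+1-g_0,\quad b_+=\frac{k_++e_0}4+1-g_0,\quad a_-=\frac{k_-}4+1,\quad b_-=\frac{3k_-}4+1
\]
are positive integers. Let $R_+$ be the connected sum of $R_0$ with $a_+$ local projective planes of Euler number $2$ and $b_+$ of Euler number $-2$. In a ball missing $R_+$, form $R_-$ in the same way from an unknotted sphere, using $a_-$ and $b_-$. Then
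\[
\chi(R_\pm)=-k_\pm,\qquad e(R_\pm)=\pm k_\pm .
\]
The surface $R=R_+\cup R_-$ is dual to $w_2(M)$, and $e(R)=-\sigma$.

Since $R_\pm\cong T^2\#k_\pm RP^2$, a $k_\pm$-fold covering of $T^2$ induces a $k_\pm$-fold covering $R_\pm\to N_\pm$. Let $W'\to R$ be the pullback of the disk bundle $V\to N$. It has the same $w_1$ as $W\to R$ and, on each component, twice its twisted Euler number. These invariants classify plane bundles over a closed surface. So there is an orientation preserving map $W\to W'$ which is $z\mapsto z^2$ on the fibers. Let $q$ be its composition with $W'\to V$.

The differential $dq$ trivializes $TE\oplus\R$ over $\Bd E=\Bd W$. To extend the trivialization, we first have to extend the corresponding spin structure $\mathfrak s$. This does not extend over the meridian disks of $R$, because the derivative of $z^2$ turns once along the unit circle. Since $R$ is dual to $w_2(M)$, there is a spin structure $\mathfrak s_E$ on $E$ with the same property. The difference $\mathfrak s-\mathfrak s_E\in H^1(\Bd W;\Z_2)$ vanishes on the fibers, so it comes from a class in $H^1(R;\Z_2)$. Let $C\subset R$ be a closed 1-manifold dual to this class, and orient it.

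The normal bundle of $C$ in $W'$ is oriented. So a local coorientation of $C$ in $R$ orients the fibers of $W'$, and reversing the one reverses the other. Hence there is a well defined automorphism of $W'$ which rotates the fibers through one full turn as one crosses a neighborhood of $C$, and is the identity elsewhere. Along a loop in $R$, its differential makes one full turn for each crossing with $C$. It therefore changes the spin structures of $W'$ by the class dual to $C$. After inserting this automorphism in the definition of $q$, we have $\mathfrak s=\mathfrak s_E$ on $\Bd W$.

As $\pi_2(SO(5))=0$, the trivialization now extends over the 3-skeleton of $E$. The last obstruction lies in $H^4(E,\Bd E;\pi_3(SO(5)))\cong\Z$, and up to sign it is half the relative Pontryagin number $p_1(E)$. Relative to our trivialization, $p_1(E)+p_1(W)=3\sigma$. So it is enough to show that $p_1(W)=-3e(R)$.

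Both sides are doubled on passing to the orientation cover of $R$, so we may compute as if $R$ were oriented. Then $TW=A\oplus L$ and $q^*TV=A\oplus L^2$, where the complex line bundles $A$ and $L$ are pulled back from the tangent and the normal bundle of $R$. Over $\Bd W$, the isomorphism $dq$ is homotopic to the sum of $\id_A$ and multiplication by the tautological section of $L$. Extend $A$ to the double $DW$ by pullback, and extend $L$ as the line bundle dual to $R$. The stable trivialization of $q^*TV$ is defined on all of $W$, so
\[
p_1(W)=\langle p_1(A\oplus L)-p_1(A\oplus L^2),[DW]\rangle=e(R)-4e(R).\qedhere
\]
\end{proof}

\head{Finitely many pieces}
By Lemma \ref{filling}, the map $q$ extends to $M$ with only spheres as further singular components. However, their images depend on $M$. To control them, we cut $E$ into pieces taken from a finite list which is independent of $M$. This is in the spirit of Cooper and Thurston \cite{CT88} (see also \cite{CMP25}), but our pieces have to carry a formal immersion.

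\begin{proof}[Proof of Proposition \ref{presentation}]
{\sl Step 1: an almost flat immersion in $\R^5$.} Let $c:Y\times(0,\infty)\to\R^5$ be the cone $c(y,r)=ry$. Its differential is homotopic to that of an outer collar of $V$ in $S^4$: rotate the radial direction into the normal direction of $Y$ in $S^4$.

Given $M$, apply Lemma \ref{characteristic}, and let $\pi:\Bd E\to Y$ be the ordinary covering induced by $q$. By the previous remark and (H1), there is an immersion $g:E\to\R^5$ with $g(x,r)=r\pi(x)$ on a collar of $\Bd E$, where $r=1$ on the boundary and $r$ increases inwards. For $T>0$ write
\[
M=W\cup(\Bd E\times[0,T])\cup E .
\]
From now on $r$ is the second coordinate of this cylinder, extended to $E$ by the constant $T$. Define an immersion $g_T:M-W\to\R^5$ as $r\pi(x)$ on the cylinder and as $Tg$ on $E$. Let $\nu$ be its unit normal, and put $\Theta(x,s)=g_T(x)+s\nu(x)$ for $(x,s)\in(M-W)\times\R$.

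Let $\varepsilon>0$ be a small absolute constant, as required in Step 2. We can choose $\rho\ge100$ {\sl independent of $M$}, and then $T>6\rho$ depending on $M$, so that the following holds.
\begin{itemize}
\item[$(*)$] If $r(x)\ge\rho/2$, then $\Theta$ maps a neighborhood of $(x,0)$ diffeomorphically onto the ball of radius $30$ about $g_T(x)$. In this chart, the function $s$ is within $\varepsilon$ in the $C^1$ norm of the affine function $y\mapsto\langle y-g_T(x),\nu(x)\rangle$.
\end{itemize}
Indeed, this is true along any compact part of an immersed hypersurface, once it is dilated enough. Applying this to the part $r=1$ of the cone $c$ gives $\rho$, and the charts of the cone lift to $M$ for $\rho/2\le r\le T/2$. The part $r\ge T/2$ is the dilation by $T$ of a fixed compact immersed hypersurface, and this gives $T$.

\smallskip
{\sl Step 2: rounding.} Fix a smooth function $\varphi$ on $\R^5$, supported in the ball of radius $3$, such that $\sum_{v\in\Z^5}\ell(v)\varphi(y-v)=\ell(y)$ for all affine functions $\ell$. For example, convolve $\prod_i\max(0,1-|y_i|)$ with an even mollifier of small support. In each chart of $(*)$, on the concentric ball of radius $20$, put
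\[
\tilde s(y)=\sum_{v\in\Z^5}\varepsilon\lfloor s(v)/\varepsilon\rfloor\,\varphi(y-v).
\]
The definitions agree where charts overlap in $(M-W)\times\R$. Comparing with the affine function in $(*)$, we see that $\tilde s-s$ has $C^1$ norm at most an absolute constant times $\varepsilon$. The same holds for $s'-s$, where $s'=s+\kappa(r)(\tilde s-s)$ and $\kappa$ is a fixed cutoff function with $|\kappa'|\le1$, equal to $0$ for $r\le\rho$ and to $1$ for $r\ge2\rho$.

So, if $\varepsilon$ is small, the zero set of $s'$ in $\{|s|\le10\}$ is the graph of a smooth function $u:M-W\to(-1,1)$. The immersion $g'(x)=\Theta(x,u(x))$ is regularly homotopic to $g_T$. It has two further properties.
\begin{itemize}
\item[(i)] For $r\le5\rho$ we have $g'=c'\circ(\pi\times\id)$, where $c'$ is the result of the same construction applied to $c$. In particular, $c'$ does not depend on $M$.
\item[(ii)] If $r(x)>4\rho$, then near any unit cube containing $g'(x)$ the sheet of $g'$ through $x$ is the zero set of $\tilde s$. With its coorientation, it is determined by the rounded values of $s$ at the lattice points within distance $4$ of the cube. These values lie in the finite set $\varepsilon\Z\cap[-10,10]$.
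\end{itemize}
Thus, up to translations by $\Z^5$, finitely many hypersurfaces describe $g'$ locally on $\{r\ge\rho\}$, for all $M$ at once. By Sard's theorem, we can fix a translate of the unit cubical grid of $\R^5$ whose faces of all dimensions are transversal to all of them.

Fix an outer collar $\iota:Y\times[0,4\rho]\to S^4$ of $V$. Fix also a formal immersion of $Y\times(0,5\rho]$ in $S^4$ which equals $d\iota$ for $r\le3\rho$ and $dc'$ for $r\ge4\rho$. Pull it back by $\pi\times\id$ and extend it by $dg'$. We obtain a formal immersion $\Phi$ of $M-W$ in $S^4$.

\smallskip
{\sl Step 3: the pieces.} Consider the components of the preimages under $g'$ of the closed cubes of the grid, of all dimensions. We call {\sl pieces} the 4-dimensional components that meet $\{r\ge2\rho\}$, and all the components contained in these. By transversality, a piece is a compact manifold with corners, whose boundary is a union of pieces of lower dimension. Two pieces meet in a union of pieces. Each piece lies in one chart of $(*)$, so $g'$ embeds a neighborhood of it as an almost flat hypersurface. In particular, the 4-dimensional pieces have non-empty boundary. Also, $r$ varies by less than $10$ on a piece.

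Two pieces, possibly in different manifolds, are {\sl equivalent} if there is an orientation preserving diffeomorphism between the germs of the manifolds along them, which preserves $\Phi$ and which corresponds under $g'$ to a translation by $\Z^5$ carrying one cube to the other. Such an equivalence is unique, and it restricts to equivalences between the boundary pieces.

There are only finitely many equivalence classes. Indeed, by (i) a piece meeting $\{r\le4\rho\}$ is a diffeomorphic lift of one of finitely many pieces of $c'$, and $\Phi$ is lifted with it. Near all the other pieces $\Phi=dg'$, and (ii) applies.

\smallskip
{\sl Step 4: the covering.} For each class of pieces $P$ of dimension at most $3$, we choose a germ along $P$ of a homotopy from $\Phi$ to the differential of an immersion in $S^4$. We proceed by induction on the dimension. The germs already chosen fit together along $\Bd P$, and they extend along $P$ by the homotopy extension property and (H2). If $\Phi$ is already holonomic near $P$, we choose the stationary homotopy; the same rule has then been applied to $\Bd P$. We make the choice on one representative and transport it by the equivalences.

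Let now $P$ represent a class of dimension $4$. We have an immersion in $S^4$ near $\Bd P$, and the homotopy shows that its differential extends to a formal immersion of $P$. Lemma \ref{filling}, applied to the complement of a thin collar of $\Bd P$, extends the immersion to a spherical branched immersion of $P$. Again, if $\Phi$ is holonomic near $P$, we use the immersion it defines.

For every $M$, these maps fit together on the union of the pieces, which is a neighborhood of $\{r\ge2\rho\}$. The pieces that meet its frontier lie in $\{r<3\rho\}$, and on them the map is $\iota\circ(\pi\times\id)$. So the map extends by this formula over the rest of the cylinder, and by $q$ over $W$. We obtain a branched immersion $M\to S^4$. Its singular surface consists of $R$ and of copies of the singular spheres of the finitely many representatives. Let $S_1,\dots,S_m$ be the images of the latter spheres.

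Finally, a tubular neighborhood of a singular sphere double covers a tubular neighborhood of its image. By composing there with a compactly supported diffeomorphism, we can realize any small isotopy of the image. Doing so in the representatives, we make $N\cup S_1\cup\dots\cup S_m$ a nodal surface.
\end{proof}

\section{Getting the universal surface in $S^4$}\label{surface}

We now prove the existence statements of Theorem A. We shall use Move 2 both to remove the nodes and to join all the spheres $S_j$ to $N_+$. For the second purpose the coverings have to be prepared by grafting.

\head{The sites}
Let $\mathcal P$ be the family of coverings given by Proposition \ref{presentation}, and let $p_0:S^4\to S^4$ be a copy of the one for $M=S^4$. Perturb $p_0$ as at the end of the last proof, so that its singular spheres have distinct new images $S_{m+1},\dots,S_n$ and
\[
G_0=N_+\cup N_-\cup S_1\cup\dots\cup S_n
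\]
is a nodal surface. Two members of $G_0$ meet in an even number of points, since $H_2(S^4;\Z_2)=0$. Group these points in pairs. Around each such pair take a pair of small sites, with $h$ preserving each of the two members. Moreover, for each $j\le n$ take a pair of sites $B_j$ on $S_j$ and $B'_j$ on $N_+$, away from the nodes, with base points $x_j$ and $x'_j$. All the sites are to be disjoint.

For $j>m$, the covering $p_0$ has exactly one block over $B_j$. Choose a path $\gamma_j$ from $x_j$ to $x'_j$ in $S^4-G_0$ which lifts to a path from this block to a block over $B'_j$. This is possible because $S^4-p_0^{-1}(G_0)$ is connected.

Next, take small disjoint 3-balls $\Delta_j$ for $j\le m$ and $\Delta'_j$ for $j\le n$, which miss $G_0$, the sites and the paths $\gamma_j$. Their boundaries form a trivial link $U$. Let $\delta_j$ (resp.\ $\delta'_j$) be a path from $x_j$ to $x'_j$ in $S^4-(G_0\cup U)$ which crosses $\Delta_j$ (resp.\ $\Delta'_j$) once and misses the other 3-balls.

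\head{Matching the blocks}
We modify each $p\in\mathcal P$ in two rounds.

In the first round, consider each $j\le m$ and each block $\beta$ over $B_j$. Lift $\delta_j$ starting from one sheet of $\beta$, until it reaches a lift of $\Delta_j$. Different blocks give different lifts. In a new copy of $p_0$, select a lift of $\Delta_j$ by lifting $\delta_j$ backwards from a block over $B'_j$. Graft this copy along the two lifts. Now $\delta_j$ lifts to a path from $\beta$ to a block over $B'_j$ in the grafted copy.

After this round we have, for every $j\le n$, an injection from the blocks over $B_j$ to the blocks over $B'_j$. For $j\le m$ it is given by $\delta_j$, as the copies of $p_0$ have no blocks over $B_j$. For $j>m$ it is given by $\gamma_j$, as the blocks over $B_j$ lie in the copies of $p_0$, one in each.

In the second round, consider each $j\le n$ and each block $\beta'$ over $B'_j$ which is not in the image of this injection. The double cover of $S^4$ branched over the unknotted sphere $S_j$ is $S^4$. It has one block over $B_j$, and none over the other $B_l$ or over any $B'_l$. Graft a copy of it along lifts of $\Delta'_j$, selected as before, so that $\delta'_j$ lifts to a path from its block to $\beta'$.

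A grafting does not affect the lifts of paths which miss its 3-ball. So we have obtained a family of coverings over $G_0\sqcup U$, with the same total spaces as before, for which each pair $(B_j,B'_j)$ is matched.

The pairs of sites at the nodes are matched automatically. Indeed, let $A$ be one of the two members through such a pair. The blocks branched over $A$ correspond to the transpositions in the monodromy of the local meridian of $A$. Take an arc in $A$ between the two sites, avoiding the nodes, and push it off $A$ to a path from $x$ to $x'$. This path conjugates one local meridian to the other or to its inverse, so its lifts give a bijection between those blocks. The two paths obtained from the two members match the pair.

\head{The final surface}
Apply Lemma \ref{tubing}. The pairs of sites at the nodes add handles to the individual members, while the pairs $(B_j,B'_j)$ join every $S_j$ to $N_+$. Hence $F_0$ has exactly two components $F_+$ and $F_-$, both non-orientable. Every closed connected oriented $M$ has a covering $p$ over $F_+\cup F_-\cup U'$, branched over both $F_+$ and $F_-$, where $U'$ is a fixed trivial link. After two more stabilizations, $p$ is branched over at least two components of $U'$.

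Now apply Lemma \ref{folding} to $F_0$ and $U'$. The composition $f\circ p$ is branched over the four component surface
\[
F=K_1\cup K_2\cup f(F_+)\cup f(F_-),
\]
with indices in $\{1,2,4\}$. The composition $f'\circ p$ is branched over the five component surface $K_1\cup K_2\cup K_3\cup f'(F_+)\cup f'(F_-)$. Its indices are at most $2$, because $F_0\cup U'$ misses the singular surface of $f'$. \qed

\section{Getting a universal pair of ribbon disks}\label{ribbon}

Here we prove the existence statement of Theorem B. We start from the theorem of Piergallini and Zuddas, in the form given in Section 4 of \cite{PZ05}: {\sl there is a ribbon surface $F\subset B^4$ such that every 2-handlebody is a cover of $B^4$ branched over $F$ with all indices at most $2$.}

\head{Trading bands for disks}
Write $F$ as a trivial family of disks $F_0$ with bands attached. Given a covering $M\to B^4$ as above, let $p:M_0\to B^4$ be the induced covering branched over $F_0$. The preimage of a band consists of disks and annuli, and $M$ is obtained from $M_0$ by attaching a 2-handle along the core of each annulus, framed by the annulus (Montesinos \cite{M78}).

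Each band has a neighborhood $D\times[-1,1]\subset S^3$, with $D$ a disk, which meets $\Bd F_0$ in $\{x_1,x_2\}\times[-1,1]$. The band is $\gamma\times[-\frac12,\frac12]$, where $\gamma$ is the segment from $x_1$ to $x_2$. The meridians of $x_1$ and $x_2$ have the same monodromy $\prod_a(i_a\;j_a)$, a product of disjoint transpositions.

Add two separate trivial disks, whose boundaries meet this neighborhood in $\{x_3\}\times[-1,1]$ and $\{x_4\}\times[-1,1]$, where $x_1,\dots,x_4$ lie in this order on a line. Give them the monodromies $\prod_a(j_a\;k_a)$ and $\prod_a(k_a\;l_a)$, where the $k_a$ and $l_a$ are new sheets. These are stabilizations, so they change neither $M_0$ nor the framed attaching link. Now $p^{-1}(D)$ consists of disks of degree one and of an annulus of degree four for each $a$. Each annulus contains exactly one closed component of $p^{-1}(\gamma)$, which is a core of it.

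Let $\sigma_1,\sigma_2,\sigma_3$ be the standard half twists of $(D,\{x_1,\dots,x_4\})$. The braids $\sigma_1$, $\sigma_2^3$ and $\sigma_3^3$ preserve the monodromy; the last two are those of the Montesinos move \cite{M85}. Their images generate the permutation group of the four points. So a fixed product $\beta$ of them takes $\{x_1,x_2\}$ to $\{x_3,x_4\}$. It lifts to a homeomorphism of $p^{-1}(D)$ preserving each component. Hence each annulus contains exactly one closed component of $p^{-1}(\beta(\gamma))$, which is again a core. Cores of an annulus are isotopic. Therefore, replacing the band by $\beta(\gamma)\times[-\frac12,\frac12]$ changes the framed attaching link only by an isotopy inside $p^{-1}(D\times[-1,1])$, and does not change $M$.

Do this for all the bands. We obtain a universal ribbon surface $F'$, whose components are the disks of $F_0$ and one new disk for each band. Each component, taken alone, is a trivial disk. For the new ones, this holds because $\beta(\gamma)$ is isotopic to the segment from $x_3$ to $x_4$ once $x_1$ and $x_2$ are forgotten.

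\head{Joining the disks}
As in the constructions of universal knots and links (cf.\ \cite{T82} and \cite{HLM85}), we now find $F'=D_1\cup\dots\cup D_k$ inside the preimage of a surface with fewer components.

Let $A\subset B^4$ be a trivial disk. Take disjoint 4-balls $H,H'\subset B^4-A$, each a standard neighborhood of a point of $S^3$. Put $F'$ in $H$ and a trivial disk $D_0$ in $H'$. Join $D_0$ to the disks $D_i$ by disjoint bands $b_i\subset S^3-\Bd A$. We require that $b_i$ leave $H'$ once, enter $H$ once, and wind around $\Bd A$ exactly $2^i$ times more than a fixed path from $H'$ to $H$. The result is a ribbon disk $K$ disjoint from $A$.

Let $\omega:B^4\to B^4$ be the cyclic covering of degree $n=2^{k+1}$ branched over $A$. Index the lifts of $H$, $H'$ and $K$ by $\Z_n$, so that $K_v$ contains the copy of $D_0$ in $H'_v$ and the copy of $D_j$ in $H_{v+2^j}$. Consider
\[
L=K_{-2}\cup K_{-4}\cup\dots\cup K_{-2^k}.
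\]
It contains the whole copy of $F'$ in $H_0$, with one disk in each component. The differences $2^j-2^i$ with $i\ne j$ are distinct and non-zero modulo $n$. So, if $v\neq0$, the surface $L$ meets $H_v$ in at most one disk, together with the end of one band.

Such a disk is trivial, and its band leaves $H_v$ only once. So it is a trivial boundary connected summand of $L$, and an isotopy retracts it together with its band. After all these retractions, each copy of $D_0$ in $L$ has only one band left, and is retracted in the same way. Thus $L$ is isotopic to $F'$.

It follows that every 2-handlebody has a covering $p$ branched over $L\subset\omega^{-1}(K)$. Then $\omega\circ p$ is branched over the ribbon surface $A\cup K$, which consists of two disks. \qed

\section{Counting the components}\label{bounds}

The lower bounds of Theorem A follow from a more precise statement.

\begin{proposition}\label{lower}
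Suppose that every closed connected orientable 4-manifold is a cover of $S^4$ branched over the smooth surface $F$. Then at least two components of $F$ are spheres and at least two are not. If the indices can always be taken at most $2$, then at least three components are spheres.
\end{proposition}

\begin{proof}
Let $p:M\to S^4$ be a covering of degree $d$ branched over $F$, and orient $M$ by $p$. Let $\Sigma$ range over the components of $p^{-1}(F)$, and let $m_\Sigma$ be the index along $\Sigma$. If $\Sigma$ covers the component $F_i$ with degree $k_\Sigma$, then $m_\Sigma\, e(\Sigma)=k_\Sigma\, e(F_i)$. Moreover,
\[
\chi(M)=2d-\sum_\Sigma(m_\Sigma-1)\chi(\Sigma),\qquad \sigma(M)=-\frac13\sum_\Sigma(m_\Sigma^2-1)\,e(\Sigma).
\]
The first formula is that of Riemann and Hurwitz; for the second see \cite{V84}.

Take $M=\#_2(S^1\times S^3)$, which has $\chi(M)=-2$ and no second homology. Suppose that $\Sigma$ lies over a projective plane $F_i$, so that $e(F_i)=\pm2$ by \cite{Ma69}. It cannot be a sphere, since it would have self-intersection $\pm4/m_\Sigma\neq0$. So it is a projective plane with $e(\Sigma)=\pm2/m_\Sigma$. This number is even because $H_2(M;\Z_2)=0$, and hence $m_\Sigma=1$. Thus only the spheres of $F$ contribute positively to the first sum. Each of them contributes at most $2(d-1)$, and at most $d$ if all indices are at most $2$. The sum equals $2d+2$, so there are at least two spheres, and at least three in the second case.

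Spheres in $S^4$ have Euler number zero. Taking $M=CP^2$, we see that some component $F_1$ has $e(F_1)\ne0$, and so is not a sphere. Suppose that all the other components are spheres. Then all the non-zero terms of the second sum have the same sign. So, whenever $\sigma(M)=0$, the covering is unbranched over $F_1$ and its singular surface consists of spheres. The complement of these spheres immerses in $S^4$, hence it is spin. Therefore $w_2(M)$ is dual to a sum of spherical classes.

Now let $X$ be Mumford's fake projective plane \cite{Mu79}, a closed aspherical oriented 4-manifold with $b_2=1$, and take $M=X\#\overline X$. Then $\sigma(M)=0$. Also $\pi_2(M)=0$, because the universal cover of $M$ is made of punctured contractible 4-manifolds glued along 3-spheres. So $w_2(M)=0$. This is a contradiction, since the intersection form of $M$ is odd.
\end{proof}

To complete the proof of Theorem B, let $M=\natural_2(S^1\times B^3)$ be a $d$-fold cover of $B^4$ branched over a connected surface $F$. Since $\Bd M$ is not a union of 3-spheres, $F$ has boundary. So every component $\Sigma$ of its preimage has boundary, and $\chi(\Sigma)\le1$. This gives the contradiction
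\[
-1=\chi(M)=d-\sum_\Sigma(m_\Sigma-1)\chi(\Sigma)\ge d-(d-1)=1 .
\]
In particular, Question 2 of \cite{PZ05} has a negative answer. \qed

\section{Final remarks and questions}

Theorem A can be restated in the language of orbifolds, as was done in dimension three in \cite{HLMW87}. Give order $4$ to the two spheres of $F$, and order $2$ to its other two components. Then every closed connected orientable 4-manifold is the underlying space of a finite cover of this one orbifold.

Proposition \ref{lower} shows that a universal surface with four components must have exactly two spheres, as ours does. On the other hand, we have not estimated the genera of $F_+$ and $F_-$, which depend on the finite list of pieces of Section \ref{nodal}. Nor does the proof provide a diagram of $F$.

\begin{question}
What are the least possible genera in a universal surface with four components? Is there such a surface simple enough to be drawn?
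\end{question}

Theorem B concerns 2-handlebodies, while every compact orientable 4-manifold with non-empty boundary is a branched cover of $B^4$ (cf.\ \cite{PZ19}). Our stabilizations in Section \ref{nodal} use whole copies of $S^4$, so that argument does not apply directly to the ball.

\begin{question}
Is there a surface in $B^4$ which is universal for all compact connected orientable 4-manifolds with non-empty boundary?
\end{question}

\end{document}
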